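\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathbb H}
\newcommand{\eps}{\varepsilon}

\title[Rigidity at the exponent $2/3$]{Rigidity of isometric immersions at the H\"older exponent $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
Borisov proved that $C^{1,\gamma}$ isometric immersions of a positively curved sphere into $\R^3$ are rigid when $\gamma>2/3$. We prove that they are rigid when $\gamma=2/3$, and even when the modulus of continuity of the derivative exceeds $r^{2/3}$ by a small power of the logarithm. Flat surfaces of the same regularity are developable. Both results follow from a degree formula for planar mappings with bounded Jacobian, in which the exponent $2/3$ cannot be lowered. The proof lifts the mapping to the Heisenberg group and tests the contact equation on small loops. It also shows that the $2/3$-H\"older fundamental group of $\Hh^1$ is non-trivial.
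\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a surface with a Riemannian metric $g$. A $C^1$ mapping $F\colon M\to\R^3$ is an \emph{isometric immersion} if $\partial_iF\cdot\partial_jF=g_{ij}$ in local coordinates. When $F$ is smooth, Gauss's theorem identifies the curvature $\kappa$ of $g$ with the Jacobian of the unit normal $N$. This forces a positively curved sphere to be convex and a flat surface to be developable. By the theorem of Nash and Kuiper \cite{Nash,Kuiper}, nothing of the kind is true in the class $C^1$.

It is a long-standing problem to locate the transition in the scale $C^{1,\gamma}$; see \cite{Gromov}. Local flexibility is known for $\gamma<1/3$ \cite{CHI}. Rigidity of positively curved surfaces for $\gamma>2/3$ was proved by Borisov in the late 1950s \cite{Borisov}. Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} gave a short proof, and De Lellis and Pakzad \cite{DP} treated flat surfaces; see also \cite{LP,Pakzad}. In these arguments the error in Gauss's theorem at the scale $r$ is estimated by $r^{3\gamma-2}$. They reach the exponent $2/3$ in classes where the error still tends to zero, such as the little H\"older class or $W^{5/3,3}$ \cite{LPS}. In $C^{1,2/3}$ the error is only bounded, and to our knowledge this critical case has remained open.

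In this paper we settle the critical case and go slightly beyond it. Fix
$$
c=10^{-7},\qquad \omega(r)=r^{2/3}\Big(1+\log\frac1r\Big)^{c},\quad 0<r\le 1 .
$$
A mapping is of class $C^{0,\omega}$ if it locally satisfies $|u(p)-u(q)|\le L\,\omega(|p-q|)$ for some $L$. It is of class $C^{1,\omega}$ if its derivative is of class $C^{0,\omega}$. In particular $C^{1,2/3}\subset C^{1,\omega}$. We have not tried to optimize $c$.

\begin{theorem}\label{weyl}
Let $g$ be a $C^2$ metric of positive curvature on $S^2$, and let $F\colon (S^2,g)\to\R^3$ be an isometric immersion of class $C^{1,\omega}$. Then $F$ is a homeomorphism onto the boundary of a convex body. Any two such immersions differ by an isometry of $\R^3$.
\end{theorem}

\begin{theorem}\label{flat}
Let $\Omega\subset\R^2$ be open, and let $F\colon\Omega\to\R^3$ be an isometric immersion of class $C^{1,\omega}$. Then $N(\Omega)$ has measure zero, and $F$ is developable. That is, either $N$ is constant near a given point, or the point is interior to an arc on which $N$ is constant and which $F$ maps onto a straight segment.
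\end{theorem}

Both theorems are deduced, along the lines of \cite{CDS,DP,LP}, from a statement about planar mappings. If $u$ is H\"older continuous with an exponent greater than $1/2$ and $u_\eps$ is its mollification, then $\det Du_\eps$ converges in the sense of distributions. The limit is the \emph{distributional Jacobian} of $u$.

\begin{theorem}\label{degree}
Let $\Omega\subset\R^2$ be open, and let $u\colon\Omega\to\R^2$ be a mapping of class $C^{0,\omega}$ whose distributional Jacobian is a locally bounded function $k$. For every open set $U\Subset\Omega$, the push-forward of the measure $k\,dp|_U$ under $u$ is absolutely continuous. Its density equals $\deg(u,U,\cdot)$ almost everywhere outside $u(\partial U)$.
\end{theorem}

The case $k=0$ is a statement about the Heisenberg group $\Hh^1$. Wenger and Young \cite{WY} proved that every closed Lipschitz curve in $\Hh^1$ bounds a $\gamma$-H\"older disc if $\gamma<2/3$. This is false for $\gamma>2/3$ by results of Gromov and Z\"ust \cite{Zust}. The remaining exponent is listed as open by Haj{\l}asz, Mirra and Schikorra \cite[Section~1]{HMS}.

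\begin{corollary}\label{heis}
There is a closed Lipschitz curve in $\Hh^1$ that does not bound a $2/3$-H\"older disc.
\end{corollary}

\begin{remark}
Projecting the discs of \cite{WY} to the plane shows that Theorem~\ref{degree} fails in $C^{0,\gamma}$ for every $\gamma\in(1/2,2/3)$. We do not obtain rigidity of isometric immersions for any exponent below $2/3$. Such a result would have to use more about $N$ than its regularity and its Jacobian.
\end{remark}

Our method shares its use of density points and small loops with the work of Balogh, Haj{\l}asz and Wildrick \cite{BHW}. To bound the rank of a weakly contact mapping, they do not differentiate the contact equation. They pass to a density point, compare the mapping with its linear model on a small loop, and use the fact that a closed horizontal curve encloses zero area. A covering argument of Sard type then shows that the image is small.

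Our mappings have no derivative, and the area enclosed by the image of a small loop is negligible. However, the \emph{first moment} of this area is of order $r^{3\gamma}$ for a square of side $r$. When $\gamma=2/3$ it has a density, and we work at a point where this density is nearly constant. We lift the mapping to a nearly horizontal surface in $\Hh^1$ and show that the surface has to stay close to a vertical plane. Loops near a vertical plane have almost no moment, so the density vanishes.

Several ingredients have appeared elsewhere. The link between vanishing Jacobians and H\"older mappings into $\Hh^1$ is developed in \cite{LZ,Zust,HMS}. The density above is an analogue of the defect distribution of Duchon and Robert \cite{DR}. The model for Section~\ref{surfaces} is the theorem of Franchi, Serapioni and Serra Cassano \cite{FSS} that a set with constant horizontal normal is a vertical half-space, although we do not use that theorem.

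In Section~\ref{winding} we collect estimates for winding numbers. The lift to the Heisenberg group is constructed in Section~\ref{group}, and Section~\ref{surfaces} contains the main geometric argument. Theorem~\ref{degree} and Corollary~\ref{heis} are proved in Section~\ref{formula}, and Theorems~\ref{weyl} and~\ref{flat} in Section~\ref{immersions}.

We write $|\cdot|$ for the maximum norm and $\|\cdot\|$ for the Euclidean norm; $|E|$ is the Lebesgue measure of a set $E$. Squares are closed and have sides parallel to the axes. The unit square is denoted by $S$, and $\mathcal D_r$ is the family of its dyadic subsquares of side $r$. Unless stated otherwise, $C$ is an absolute constant that may change from line to line.

\section{Winding numbers}\label{winding}

For a continuous mapping $u=(u_1,u_2)$ on a square $Q$, let
$$
w_Q=w_Q(u)=\deg(u,Q,\cdot)
$$
be the winding number of $u|_{\partial Q}$. It vanishes outside $u(Q)$. Divide $Q$ into $4^j$ equal squares, cut each along a diagonal, and let $I_ju$ be the piecewise affine mapping that agrees with $u$ at the vertices. Estimates like the next one are well known; see \cite{Olbermann,HMS}.

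\begin{lemma}\label{wind}
Suppose that $Q$ has side $r$ and that
\begin{equation}\label{five}
|u(p)-u(q)|\le A\,(|p-q|/r)^{5/8}\quad\text{for }p,q\in Q.
\end{equation}
Then $|u(\partial Q)|=0$, and for every $j\ge0$ and every measurable set $E$,
\begin{gather}
\int|w_Q(u)-w_Q(I_ju)|\le CA^22^{-j/4},\label{tail}\\
\int_E|w_Q(u)|\le C\min\big\{A^2,\,A^{8/5}|E|^{1/5}\big\}.\label{equi}
\end{gather}
On the set of mappings that satisfy \eqref{five}, the map $u\mapsto w_Q(u)$ is continuous from the uniform norm to $L^1$.
\end{lemma}

\begin{proof}
The set $u(\partial Q)$ is covered by $4\cdot2^j$ sets of diameter at most $A2^{-5j/8}$, so it has measure zero. Outside it, $w_Q(I_ju)\to w_Q(u)$ pointwise. The difference $w_Q(I_{j+1}u)-w_Q(I_ju)$ is a signed sum of the characteristic functions of $4\cdot 2^j$ triangles of diameter at most $A2^{-5j/8}$. Summing over $j$ gives \eqref{tail} and the bound $CA^2$. Since $|w_Q(I_ju)|\le4\cdot2^j$, we also have
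$$
\int_E|w_Q(u)|\le C\big(2^j|E|+A^22^{-j/4}\big).
$$
If $0<|E|\le A^2$, we choose $2^{5j/4}$ comparable to $A^2/|E|$ and obtain \eqref{equi}. Continuity follows from \eqref{tail}, because $w_Q(I_ju)\in L^1$ depends continuously on the vertices of the polygon.
\end{proof}

For $0<\lambda,r\le1$ we have
\begin{equation}\label{sub}
\omega(\lambda r)\le\omega(\lambda)\omega(r)\le C\lambda^{5/8}\omega(r).
\end{equation}
Hence a mapping with the modulus $L\omega$ satisfies \eqref{five} with $A=CL\omega(r)$.

By Young's theorem \cite{Young}, under \eqref{five} the Stieltjes integral of $u_1\,du_2$ exists along every segment $[q,p]\subset Q$, and
\begin{equation}\label{young}
\Big|\int_q^pu_1\,du_2-u_1(q)\big(u_2(p)-u_2(q)\big)\Big|\le CA^2 .
\end{equation}
Green's formula for the polygons $I_ju|_{\partial Q}$ gives, in the limit,
\begin{equation}\label{green}
\int_{\partial Q}u_1\,du_2=\int w_Q(u).
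\end{equation}

\begin{lemma}\label{jac}
Under the hypotheses of Theorem~\ref{degree},
\begin{equation}\label{area}
\int w_Q(u)=\int_Qk\quad\text{for every square }Q\subset\Omega .
\end{equation}
\end{lemma}

\begin{proof}
For $z$ near $0$, consider the functions
$$
z\mapsto\int_{Q+z}\det Du_\eps=\int w_{Q+z}(u_\eps).
$$
By Lemma~\ref{wind} they converge boundedly to the continuous function $z\mapsto\int w_{Q+z}(u)$. They also converge in the sense of distributions to the continuous function $z\mapsto\int_{Q+z}k$. The two limits agree.
\end{proof}

The proof of Theorem~\ref{degree} will use the Jacobian only through \eqref{area}.

\section{The Heisenberg group}\label{group}

We identify $\Hh^1$ with $\R^3$, equipped with the contact form and the horizontal vector fields
$$
\alpha=dt-x\,dy,\qquad X=\partial_x,\qquad Y=\partial_y+x\,\partial_t .
$$
The left translations $(x,y,t)\mapsto(x+x_0,y+y_0,t+t_0+x_0y)$ preserve $\alpha$. For a mapping $f=(u,\tau)=(u_1,u_2,\tau)$ into $\Hh^1$, put
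$$
V(p,q)=\tau(p)-\tau(q)-u_1(q)\big(u_2(p)-u_2(q)\big).
$$
This quantity is invariant under left translations of $f$. The Carnot--Carath\'eodory distance between $f(p)$ and $f(q)$ is comparable to $|u(p)-u(q)|+|V(p,q)|^{1/2}$.

Suppose that $f\colon S\to\R^3$ is continuous and piecewise affine. Define a $1$-form $\theta$ and a vector function $J=(J_1,J_2)$ by
$$
\theta=f^*\alpha,\qquad du_i\wedge\theta=J_i\,dp .
$$
Since $d\theta=-du_1\wedge du_2$, Stokes' theorem gives
\begin{equation}\label{stokes}
\int_QJ_i\,dp=\int_{\partial Q}(u_i-a)\,\theta+\int(\xi_i-a)\,w_Q(u)(\xi)\,d\xi
\end{equation}
for every square $Q\subset S$ and every $a\in\R$. Thus, if $f$ is nearly horizontal, $J$ is the density of the first moment of the enclosed area.

From now on $K$ is a large power of $2$, and
$$
\delta=K^{-34},\qquad\rho=\delta^{84},\qquad\eta=\rho^{16}=K^{-45696}.
$$
All inequalities involving these numbers are asserted for sufficiently large $K$. Let $e_1=(1,0)$. We call a continuous piecewise affine mapping $f=(u,\tau)\colon S\to\R^3$ \emph{$K$-uniform} if, for all $p,q\in S$,
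\begin{itemize}
\item[(a)] $|u(p)-u(q)|\le K|p-q|^{2/3}$;
\item[(b)] $|V(p,q)|\le K(|p-q|+\eta)^{4/3}$;
\item[(c)] $|\theta|\le\eta$ and $|J|\le K$;
\item[(d)] $\sum_{Q\in\mathcal D_\eta}\big|\int_Q(J-e_1)\,dp\big|\le\eta$.
\end{itemize}

\begin{lemma}\label{lift}
Let $K$ be sufficiently large. Suppose that $v\colon S\to\R^2$ satisfies $v(0)=0$ and
\begin{gather}
|v(p)-v(q)|\le K^{1/9}\omega(|p-q|),\label{h1}\\
\Big|\int w_Q(v)\Big|\le\eta^4|Q|\quad\text{for all dyadic }Q\subset S,\label{h2}\\
\sum_{Q\in\mathcal D_\eta}\Big|\int\xi\,w_Q(v)(\xi)\,d\xi-|Q|\,e_1\Big|\le\frac\eta2.\label{h3}
\end{gather}
Then there is a $K$-uniform mapping.
\end{lemma}

\begin{proof}
Let $h=\eta^{12}$ and $L=K^{1/8}$. Then $K^{1/9}\omega(s)\le Ls^{2/3}$ for $h\le s\le1$.

At a vertex $p$ of the grid $\mathcal D_h$, let $\tau(p)$ be the integral of $v_1\,dv_2$ along the path that runs from $0$ to $p$ first horizontally and then vertically. Let $f=(u,\tau)$ be the piecewise affine mapping that takes the value $(v(p),\tau(p))$ at each vertex $p$.

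Consider two vertices $p,q$ at distance $s\ge h$. The increment $\tau(p)-\tau(q)$ is the integral of $v_1\,dv_2$ along a two-segment path from $q$ to $p$, plus the integral around a grid rectangle of area at most $s$. By \eqref{green} and \eqref{h2}, the latter is at most $\eta^4s\le s^{4/3}$ in absolute value. Hence \eqref{young} gives $|V(p,q)|\le CL^2s^{4/3}$. Evaluating $du$ and $\theta$ on the edges of each triangle, we find
\begin{equation}\label{scales}
|Du|\le CLh^{-1/3},\qquad|\theta|\le CL^2h^{1/3}.
\end{equation}
So $|J|\le CL^3$, and (c) holds. Conditions (a) and (b) pass from the vertices to arbitrary points by \eqref{scales} and the identity
$$
V(p,q)=V(p,p')+V(p',q)+\big(u_1(p')-u_1(q)\big)\big(u_2(p)-u_2(p')\big).
$$

Finally, let $Q\in\mathcal D_\eta$. Since $u$ and $v$ are bounded by $L$, formulas \eqref{stokes}, \eqref{scales} and \eqref{tail} yield
$$
\Big|\int_QJ\,dp-\int\xi\,w_Q(v)(\xi)\,d\xi\Big|\le CL^3\big(\eta h^{1/3}+\eta^{4/3}(h/\eta)^{1/4}\big)\le CL^3\eta^4 .
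$$
There are $\eta^{-2}$ such squares, so (d) follows from \eqref{h3}.
\end{proof}

\section{Almost horizontal surfaces}\label{surfaces}

This section is devoted to the following result.

\begin{proposition}\label{main}
If $K$ is sufficiently large, then there is no $K$-uniform mapping.
\end{proposition}

The parameters make the proof look heavier than it is, so we first describe the ideal case $\eta=0$. Away from its boundary, the surface $f$ bounds an integer-valued function $\chi$. The condition $J=e_1$ says that $X\chi=0$ and that $Y\chi$ is the push-forward of the Lebesgue measure under $f$. Thus $\chi$ depends only on $(y,t)$. Since $\partial_y\chi+x\,\partial_t\chi\ge0$ for all small $x$, the function $\chi$ increases along a whole cone of directions around the $y$-axis. It increases strictly, and hence by at least $1$, whenever we cross the surface.

Now take a small square of side $r$ whose image is near the origin. The image of its boundary has a moment of order $r^2$, so $u_2$ varies on the square by about $r^{2/3}$. By (b), the $t$-coordinate varies much less. We can therefore cross the surface a very large number of times while moving in the directions of the cone. This contradicts the local boundedness of $\chi$.

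\subsection{Proof of Proposition~\ref{main}}
Suppose that $f=(u,\tau)$ is $K$-uniform.

\smallskip
\emph{Step 1. Squares have large images.}
Let $Q$ be a dyadic square of side $r\ge\eta^{1/4}$. We use \eqref{stokes} with $i=1$ and $a\in u_1(Q)$. By (d), the left-hand side is at least $r^2-\eta$. By (a) and (c), the boundary term is at most $CK\eta$. Hence \eqref{equi}, with $A=Kr^{2/3}$, gives
$$
\frac{r^2}2\le Kr^{2/3}\int_{u(Q)}|w_Q|\le C\,(Kr^{2/3})^{13/5}\,|u(Q)|^{1/5}.
$$
Using (a) once more, we conclude that
\begin{equation}\label{large}
|u(Q)|\ge K^{-14}r^{4/3},\qquad\operatorname{osc}_Qu_2\ge K^{-15}r^{2/3}.
\end{equation}

Cover $\partial S$ by segments of length $\delta^{3/2}$. By (a), the closed $\delta$-neighborhood of $u(\partial S)$ has area at most $CK^2\delta^{1/2}<K^{-14}$. So there is $p_0\in S$ with $\operatorname{dist}(u(p_0),u(\partial S))>\delta$. After a left translation we may assume that $f(p_0)=0$. Then $f(\partial S)$ misses the cube $W=[-\delta,\delta]^3$. Moreover $|u|\le K$, and so by (a) and (b)
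\begin{equation}\label{eucl}
|f(p)-f(q)|\le CK^2(|p-q|+\eta)^{2/3}.
\end{equation}

\smallskip
\emph{Step 2. The function bounded by the surface.}
The polygon $f(\partial S)$ bounds a piecewise affine disc in $\R^3\setminus W$. Together with $f$, this disc forms a closed surface. Let $\chi$ be its winding number. Then $\chi$ is integer-valued and locally constant in $W\setminus f(S)$, and
$$
\int\chi\,d\beta=\int_Sf^*\beta
$$
for all smooth $2$-forms $\beta$ supported in the interior of $W$. Take $\beta=a\,dx\wedge\alpha+b\,dy\wedge\alpha$. Since $d\beta=(Xb-Ya)\,dx\wedge dy\wedge dt$, we get
$$
\int\chi\,(Xb-Ya)=\int_S\big(a(f)J_1+b(f)J_2\big)\,dp .
$$

Let $\mu$ be the push-forward under $f$ of the Lebesgue measure on $S$. On each square of $\mathcal D_\eta$, the functions $a(f)$ and $b(f)$ are nearly constant by \eqref{eucl}. Using (c), (d) and $CK^3\eta^{2/3}\le\eta^{1/2}$, we obtain
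\begin{equation}\label{weak}
\Big|\int\chi\,(Xb-Ya)-\int a\,d\mu\Big|\le\eta^{1/2}\big(\|a\|_{C^1}+\|b\|_{C^1}\big).
\end{equation}

\smallskip
\emph{Step 3. Monotonicity.}
Fix an even smooth function $\varphi\ge0$, supported in $(-1,1)$, with integral $1$ and with $\varphi\ge1/2$ on $[-1/2,1/2]$. Let $\chi_\rho$ and $\mu_\rho$ be the Euclidean convolutions of $\chi$ and $\mu$ with the kernel $\rho^{-3}\varphi(x/\rho)\varphi(y/\rho)\varphi(t/\rho)$.

Let $a$ be this kernel centered at a point $\zeta=(x_0,y_0,t_0)$ with $|\zeta|\le\delta/2$. Since $\varphi$ is even, $(x-x_0)\,\partial_ta=Xb$ for a function $b$ supported in the $\rho$-neighborhood of $\zeta$. Both $a$ and $b$ have $C^1$ norm at most $C\rho^{-4}$, and
$$
X\chi_\rho(\zeta)=-\int\chi\,Xa,\qquad Y\chi_\rho(\zeta)=\int\chi\,(Xb-Ya).
$$
Put $\eps=\rho^3$. As $C\eta^{1/2}\rho^{-4}\le\eps$, inequality \eqref{weak} gives
\begin{equation}\label{pointwise}
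|X\chi_\rho|\le\eps,\qquad|Y\chi_\rho-\mu_\rho|\le\eps\qquad\text{on }[-\delta/2,\delta/2]^3 .
\end{equation}

For $z=(y,t)\in[-\delta/2,\delta/2]^2$, define $H(z)=\chi_\rho(0,z)$. For two such points, write $z\prec z'$ if $z'-z=\lambda(1,s)$ with $\lambda>0$ and $|s|\le\delta/2$. In that case the segment $\ell$ from $(s,z)$ to $(s,z')$ is an integral curve of $Y$. By \eqref{pointwise},
\begin{equation}\label{incr}
\Big|H(z')-H(z)-\int_\ell\mu_\rho\,dy\Big|\le3\eps .
\end{equation}
In particular, $H(z')\ge H(z)-3\eps$ whenever $z\prec z'$.

Let $D=[-\delta^3,\delta^3]^2$. Consider the segments
$$
\{(s,\,y,\,t_0+sy):|y|\le\delta/4\},\qquad(s,t_0)\in D .
$$
The map $(s,t_0,y)\mapsto(s,y,t_0+sy)$ preserves volume, and $\int\mu_\rho=1$. So on one of these segments $\int\mu_\rho\,dy\le\delta^{-6}/4$. If $(s,z_-)$ and $(s,z_+)$ are its endpoints, then $z_-\prec z\prec z_+$ for all $z\in D$. Thus \eqref{incr} implies
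\begin{equation}\label{range}
\operatorname{osc}_DH\le\delta^{-6}.
\end{equation}

\smallskip
\emph{Step 4. A long chain on the surface.}
Put
$$
r=\delta^{15},\qquad m=\delta^{-7},\qquad\sigma=K^{-15}r^{2/3}/m=K^{-15}\delta^{17}.
$$
Let $Q\in\mathcal D_r$ contain $p_0$. By \eqref{eucl}, $f(Q)\subset[-\delta^4,\delta^4]^3$. By \eqref{large}, the interval $u_2(Q)$ has length at least $m\sigma$. So there are $p_1,\dots,p_m\in Q$ with $u_2(p_{i+1})-u_2(p_i)=\sigma$. Condition (b) gives
$$
|\tau(p_{i+1})-\tau(p_i)|\le\delta^4\sigma+K(2r)^{4/3}\le\delta^2\sigma .
$$
Write $f(p_i)=(x_i,z_i)$, and set
$$
z_i^\pm=z_i\pm\frac\rho4\,(1,x_i),\qquad R_i=\frac{z_i+z_{i+1}}2+[-\delta^2\sigma,\delta^2\sigma]^2\subset D .
$$
Since $\rho\le\delta^2\sigma$, we have
\begin{equation}\label{order}
z_i^+\prec z\prec z_{i+1}^-\qquad\text{for all }z\in R_i .
\end{equation}

The segment from $(x_i,z_i^-)$ to $(x_i,z_i^+)$ is an integral curve of $Y$ centered at $f(p_i)$. By \eqref{eucl}, $f$ maps the $\rho^2$-neighborhood of $p_i$ in $S$ into the $\rho/4$-neighborhood of $f(p_i)$. The latter therefore has $\mu$-measure at least $\rho^4$. Hence $\mu_\rho\ge\rho/8$ on the segment, and \eqref{incr} gives
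\begin{equation}\label{jump}
H(z_i^+)-H(z_i^-)\ge\frac{\rho^2}{16}-3\eps .
\end{equation}

\smallskip
\emph{Step 5. The jumps are integers.}
We first show that the surface is thin. Let $s=\rho^{3/4}=\delta^{63}$, and let $q$ be a point of a square in $\mathcal D_s$. By (a) and (b), the $\rho$-neighborhood of the image of this square lies in the parallelepiped
$$
\big\{f(q)+(x,y,t):\ |x|,|y|\le CKs^{2/3},\ |t-u_1(q)y|\le CKs^{4/3}\big\}.
$$
Consequently the closed $\rho$-neighborhood of $f(S)$ has volume at most
$$
s^{-2}\cdot CK^3s^{8/3}=CK^3\delta^{42}<\delta^{40}.
$$

The box $[-\delta/2,\delta/2]\times R_i$ has volume $4\delta^5\sigma^2>\delta^{40}$. So it contains a point $(x,\zeta_i)$ outside this neighborhood. At that point $\chi_\rho$ equals an integer $n_i$, and \eqref{pointwise} gives $|H(\zeta_i)-n_i|\le\eps$. By \eqref{order}, \eqref{incr} and \eqref{jump},
$$
n_i-n_{i-1}\ge\frac{\rho^2}{16}-11\eps>0\qquad\text{for }2\le i\le m-1 .
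$$
Hence $n_{m-1}-n_1\ge m-2=\delta^{-7}-2$, which contradicts \eqref{range}.
\hfill$\Box$

\section{The degree formula}\label{formula}

When $u\in C^{0,2/3}$, the first moment has a bounded density, and Lemma~\ref{lift} applies to a blow-up of $u$ at any Lebesgue point where the density is non-zero. To allow the logarithm, we replace the Lebesgue point by a square selected with the help of a martingale.

\subsection{Proof of Theorem~\ref{degree}}
For a square $Q\subset\Omega$, define
$$
\Phi(Q)=\int\xi\,w_Q(\xi)\,d\xi-\int_Qu\,k\,dp\in\R^2 .
$$
We claim that $\Phi$ vanishes on all squares. By scaling, it suffices to prove that $\Phi(S)=0$ when $S\subset\Omega$. Suppose that $b=\|\Phi(S)\|>0$. In this proof, constants may depend on $u$, $k$ and $b$, but not on $K$.

By \eqref{area}, for every $a\in\R^2$,
\begin{equation}\label{center}
\Phi(Q)=\int(\xi-a)\,w_Q(\xi)\,d\xi-\int_Q(u-a)\,k\,dp .
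\end{equation}
Taking $a\in u(Q)$ and using \eqref{equi}, we see that $\|\Phi(Q)\|\le C\omega(r)^3$ for $Q\in\mathcal D_r$. Let $G_i$ be the function equal to $\Phi(Q)/|Q|$ on each $Q\in\mathcal D_{2^{-i}}$. Since the degree is additive, $(G_i)$ is a martingale. It satisfies
$$
\|G_i\|\le Ci^{3c}\quad(i\ge1),\qquad\int_S\|G_i\|\ge b .
$$

Choose a large $K$, write $\eta=2^{-l}$, and let $n=\eta^{-3}$. Our choice of $c$ ensures that $n^c\le K^{1/10}$. The interval $[n,2n]$ contains at least $n/(2l)$ non-overlapping blocks of length $l$. The increments of the martingale over these blocks are orthogonal in $L^2$. So there is $i\in[n,2n]$ with
$$
\int_S\|G_{i+l}-G_i\|^2\le CK^{3/5}\,\frac ln\le K\eta^3 .
$$
In particular, $\int_S\|G_{i+l}-G_i\|\le b\eta/8$. The set where $\|G_i\|\ge b/2$ contributes at least $b/2$ to $\int_S\|G_i\|$. Hence there is a dyadic square $Q_0=q_0+r_0S$, with $r_0=2^{-i}$, on which the value $e$ of $G_i$ satisfies
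\begin{equation}\label{good}
\|e\|\ge\frac b2,\qquad\frac1{|Q_0|}\int_{Q_0}\|G_{i+l}-e\|\le\frac\eta4\,\|e\| .
\end{equation}

Let $R$ be the rotation with $Re=\|e\|e_1$, and define $v\colon S\to\R^2$ by
$$
v(p)=\|e\|^{-1/3}r_0^{-2/3}\,R\big(u(q_0+r_0p)-u(q_0)\big).
$$
By \eqref{sub}, $v$ has the modulus $Cn^c\omega\le K^{1/9}\omega$, which is \eqref{h1}. For a dyadic square $Q\subset S$, let $Q'=q_0+r_0Q$. By \eqref{area} and \eqref{center},
\begin{align*}
\int w_Q(v)&=\|e\|^{-2/3}r_0^{-4/3}\int_{Q'}k\,dp,\\
\int\xi\,w_Q(v)(\xi)\,d\xi&=\|e\|^{-1}r_0^{-2}\,R\Big(\Phi(Q')+\int_{Q'}\big(u-u(q_0)\big)k\,dp\Big).
\end{align*}
In both lines the term containing $k$ is at most $C\omega(r_0)|Q|$, and $r_0\le2^{-\eta^{-3}}$. This gives \eqref{h2} and, together with \eqref{good}, also \eqref{h3}. Lemma~\ref{lift} now contradicts Proposition~\ref{main}, and the claim is proved.

Next, for $\phi\in C^2(\R^2)$ consider the additive function of squares
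$$
\Delta_\phi(Q)=\int\phi\,w_Q-\int_Q\phi(u)\,k\,dp .
$$
By \eqref{area} and the claim, it vanishes when $\phi$ is affine. Taylor's formula and \eqref{equi} therefore give $|\Delta_\phi(Q')|\le C\omega(r)^4=o(r^2)$ for the subsquares $Q'$ of side $r$ of a fixed square $Q$. Subdividing $Q$, we get $\Delta_\phi(Q)=0$. Thus the push-forward of $k\,dp|_Q$ is $w_Q\,d\xi$.

An open set $U\Subset\Omega$ is a countable union of non-overlapping squares, so the push-forward of $k\,dp|_U$ is absolutely continuous. Let $E\subset\R^2\setminus u(\partial U)$ be compact. Then $U\cap u^{-1}(E)$ is compact, so it lies in the interior of a finite union of non-overlapping squares $Q_j\subset U$. By excision and additivity, $\deg(u,U,\cdot)=\sum_jw_{Q_j}$ almost everywhere on $E$. This completes the proof.
\hfill$\Box$

\begin{remark}\label{positive}
If $k>0$, then $\deg(u,U,\xi)\ge1$ for every $\xi\in u(U)\setminus u(\partial U)$. Indeed, the degree is constant on a small disc around $\xi$, and the preimage of this disc in $U$ is open and non-empty.
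\end{remark}

\subsection{Proof of Corollary~\ref{heis}}
Let $f=(u,\tau)\colon S\to\Hh^1$ be $2/3$-H\"older. Then $u\in C^{0,2/3}$ and $|V(p,q)|\le C|p-q|^{4/3}$. Sum $V$ over fine partitions of the boundary of a square $Q$. The increments of $\tau$ cancel, and we obtain $\int_{\partial Q}u_1\,du_2=0$. So \eqref{area} holds with $k=0$.

By Theorem~\ref{degree}, $w_Q=0$ for all squares $Q$ in the interior of $S$, and hence $w_S=0$. On the other hand, a polygonal figure eight with lobes of equal area lifts to a closed horizontal curve, and its winding number is not identically zero. This curve cannot be $f|_{\partial S}$.
\hfill$\Box$

\section{Isometric immersions}\label{immersions}

We begin with Gauss's theorem in integrated form. For $C^{1,\gamma}$ immersions with $\gamma>2/3$ it is proved in \cite{CDS}, and we follow that paper in computing the Jacobian of $N$. The sphere $S^2$ carries its standard area measure.

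\begin{proposition}\label{gauss}
Let $M$ be an oriented surface with a $C^2$ metric $g$ of curvature $\kappa$, and let $F\colon M\to\R^3$ be an isometric immersion of class $C^{1,\omega}$. For every open set $U\Subset M$, the push-forward of $\kappa\,dA|_U$ under $N$ is absolutely continuous. Its density equals $\deg(N,U,\cdot)$ almost everywhere outside $N(\partial U)$.
\end{proposition}

\begin{proof}
We first work in a chart so small that $N$ takes values in an open hemisphere. Let $\Lambda$ be a diffeomorphism of the hemisphere onto a planar disc that preserves area and orientation, and put $u=\Lambda\circ N\in C^{0,\omega}$.

Let $F_\eps$ be the mollification of $F$. It is locally an immersion for small $\eps$, with metric $g^\eps$ and normal $N^\eps$. For $5/8$-H\"older functions $a$ and $b$, the commutator estimate of Constantin, E and Titi \cite{CET} (see also \cite{CDS}) says that locally
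$$
\|(ab)_\eps-a_\eps b_\eps\|_{C^1}\le C\eps^{1/4}.
$$
Applying it to the derivatives of $F$, we find that $g^\eps\to g$ locally in $C^1$.

The curvature form of a metric is the differential of a $1$-form that depends continuously on the metric and its first derivatives, namely the connection form of the orthonormalized coordinate frame, up to sign. By Stokes' theorem and Gauss's theorem for the smooth immersions $F_\eps$,
$$
\int w_Q(\Lambda\circ N^\eps)=\int_Q\kappa^\eps\,dA^\eps\longrightarrow\int_Q\kappa\,dA
$$
for every square $Q$ in the chart. The left-hand side tends to $\int w_Q(u)$ by Lemma~\ref{wind}. So \eqref{area} holds with $k\,dp=\kappa\,dA$, and Theorem~\ref{degree} proves the assertion for sets $U$ compactly contained in the chart.

In general, cut $U$ along the edges of a fine smooth triangulation. The images of the edges under $N$ have measure zero, and both the degree and the push-forward are additive.
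\end{proof}

\subsection{Proof of Theorem~\ref{weyl}}
By Proposition~\ref{gauss} and the Gauss--Bonnet theorem, $N$ has degree $1$. Fix a countable basis of the topology consisting of discs $B_j$ with smooth boundaries. The set $E=\bigcup_jN(\partial B_j)$ has measure zero.

A direction $\nu\notin E$ has at most one preimage under $N$. Otherwise some $B_j$ separates two preimages, and the argument of Remark~\ref{positive} gives
$$
1=\deg(N,B_j,\nu)+\deg(N,S^2\setminus\overline{B_j},\nu)\ge2 .
$$

Let $\mathcal K$ be the convex hull of $F(S^2)$. Since $N$ is not constant, $\mathcal K$ has non-empty interior. Suppose that $\nu=N(p)$ and that neither $\nu$ nor $-\nu$ is in $E$. The function $\nu\cdot F$ attains its maximum and its minimum at two distinct points of $N^{-1}(\{\nu,-\nu\})$. This set has at most two elements, so $p$ is one of the two points, and $F(p)\in\partial\mathcal K$. Such points $p$ are dense, because $\kappa>0$ and the push-forward of $\kappa\,dA$ is absolutely continuous. Hence $F(S^2)\subset\partial\mathcal K$.

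By invariance of domain, $F\colon S^2\to\partial\mathcal K$ is a local homeomorphism between topological spheres, and hence a homeomorphism. It is then a $C^1$ diffeomorphism that preserves the lengths of curves. Pogorelov's uniqueness theorem \cite[Chapter~III]{Pog} states that an intrinsic isometry between closed convex surfaces is the restriction of an isometry of $\R^3$. This gives the last assertion.
\hfill$\Box$

\subsection{Proof of Theorem~\ref{flat}}
The statement is local. We may thus assume that $F$ is an embedding onto the graph of a function $v\in C^{1,\omega}$, so that $N$ is a diffeomorphic function of $\nabla v$. By Proposition~\ref{gauss}, $w_Q(\nabla v)=0$ for every square $Q$ in the domain of $v$.

We use a perturbation due to Kirchheim \cite{Kirchheim}, as in \cite{LP,DP}. Suppose that $p_0\in Q$ and that $\xi=\nabla v(p_0)\notin\nabla v(\partial Q)$. For $s>0$, let
$$
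u^s(p)=\nabla v(p)+s\,(p-p_0)^\perp,
$$
where $\perp$ is the rotation by a right angle. Since $D^2v_\eps$ is symmetric, $\det D(u^s)_\eps=\det D^2v_\eps+s^2$. By Lemma~\ref{wind}, $u^s$ satisfies \eqref{area} with $k=s^2$.

If $s$ is small, then $\xi\notin u^s(\partial Q)$ and $w_Q(u^s)(\xi)=w_Q(\nabla v)(\xi)=0$. Since $u^s(p_0)=\xi$, this contradicts Remark~\ref{positive}. Therefore $\nabla v(Q)\subset\nabla v(\partial Q)$, and this set has measure zero by Lemma~\ref{wind}.

Finally, we use a theorem of Pogorelov \cite[Chapter~IX]{Pog} and Korobkov \cite{Korobkov}. If the gradient of a $C^1$ function on a planar domain has an image of measure zero, then every point either has a neighborhood on which the gradient is constant, or is interior to a segment on which it is constant. The graph of $v$ over such a segment is a straight segment, so $F$ is developable.
\hfill$\Box$

\end{document}
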